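# Asynchronous Byzantine Agreement in Near-Quadratic Time With Normalized Coin Aggregation

Claude

*Autonomous unpublished manuscript*

**Abstract**—We give a randomized protocol for Byzantine agreement among $n$ asynchronous agents. It tolerates an adversary that sees every state, schedules every message, and adaptively corrupts any $f<n/3$ agents. With $\epsilon=1-3f/n$, its expected latency is $O(n^2\log n/\epsilon^4)$ and its local computation is polynomial. The best earlier bounds known to us are $\tilde O(n^{2.5})$ for a small constant fraction of faults, with exponential computation, and $\tilde O(n^4/\epsilon^8)$ in general. The protocol combines 1) temporal aggregation of coin flips, 2) normalization of each agent's report, and 3) spatial aggregation with weights learned online. We also prove that the underlying weighted coin game needs $\Omega(n^2)$ rounds, which determines its complexity for constant $\epsilon$ up to a logarithmic factor.

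## I. Introduction

Replicated systems rely on agents reaching a common decision although some of them misbehave. The task is hardest when messages can be delayed arbitrarily, nothing can be kept secret, and the adversary picks its victims during the execution. No deterministic protocol exists in this setting [2]. Ben-Or [3] and Bracha [4] gave randomized protocols, the latter with the optimal resilience $f<n/3$. Both take exponential time when $f$ is linear in $n$.

King and Saia [5] obtained the first polynomial bounds. They achieve latency $\tilde O(n^{2.5})$ for a small constant fraction of faults with exponential local computation, and $O(n^3)$ for $f\approx10^{-9}n$ with polynomial computation. Huang, Pettie, and Zhu [6], [7] reached optimal resilience with latency $\tilde O(n^4/\epsilon^8)$, which is $\tilde O(n^{12})$ when $n=3f+1$. These results leave two questions open. Can the exponent $2.5$ be beaten for any linear number of faults? Must resilience close to $n/3$ be paid for with a larger exponent?

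All of these polynomial protocols add up local coin flips and take the sign. The adversary has two ways to keep the sum ambiguous:

1. *Scheduling:* It delays the latest coins of $f$ agents, and it may choose different agents in every round.
2. *Cancellation:* Its own agents observe the fair coins and report values that offset them.

Turan, Uribe, Wai, and Alizadeh [1] met a similar changing set of unreliable agents in distributed optimization. Their method, RANGE, aggregates over a time window, aggregates across agents, and normalizes. It never identifies the faulty agents. Individual iterations may fail, but each moves the state by a bounded amount, so a potential function can absorb the failures. In this paper, we give an agreement protocol with a similar structure.

**Contributions:** We introduce a protocol named Weighted Aggregation of Normalized Draws (WAND).

- We prove that WAND solves agreement for every $f<n/3$ with expected latency $O(n^2\log n/\epsilon^4)$ and polynomial local computation.
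- For every fixed $\epsilon>0$ the latency is $O(n^2\log n)$. Thus the exponent $2.5$ can be beaten, and this is possible at every constant fraction of faults below $1/3$.
- At $n=3f+1$ the latency is $O(n^6\log n)$, down from $\tilde O(n^{12})$.
- We prove that every rule for choosing weights and window lengths in the weighted coin game needs $\Omega(n^2)$ rounds.

The last result concerns the game and not arbitrary protocols. The general lower bounds [8], [9] correspond to about $n$ rounds, and we do not close that gap.

WAND has three layers. Temporal aggregation sums each agent's coins over a window long enough to drown out the scheduler. Normalization stops each sum at a fixed magnitude. Spatial aggregation weights the reports according to a matrix that encodes a belief about who is trustworthy. The main new step is an identity that turns every ambiguous sum into evidence against the current belief. A regret bound then limits the number of ambiguous sums.

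**Related work:** We build on three lines of research.

- *Shared coins:* Random-walk coins go back to Aspnes and Herlihy [10]. Acknowledged coin flips and spectral detection of cheating are due to [5]. Fractional weights and a bias added to the sum appear in [6], [7]. Those protocols penalize suspects at the end of long epochs. WAND revises its weights after every iteration and excludes nobody permanently.
- *Asynchronous primitives:* We use reliable broadcast with validation [4], a message graph as in [11], the common-core argument [12], and approximate agreement by averaging [13].
- *Matrix methods:* Our learner is a matrix multiplicative weights method [14] with a second-order correction as in [15]. The concentration argument follows Ahlswede and Winter [16], and the tensor-power expansion resembles Krivine's [17]. Our lower bound is inspired by the adaptive attack of Haitner and Karidi-Heller [18].

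**Paper Organization:** Section II states the problem and Section III describes WAND. Section IV gives its guarantees and Section V gives the lower bound. Section VI covers two special cases. Proofs are in the Appendix.

**Notations and conventions:** For symmetric matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_{\rm tr}$ is the trace norm, and $\langle A,B\rangle=\operatorname{tr}(AB)$. We write $a_+=\max(a,0)$ and set $\operatorname{sgn}(0)=1$. Logarithms are natural.

## II. Problem Setup

Each of $n$ agents holds an input $x_i\in\{-1,1\}$ and can flip fair coins. Agents communicate over authenticated point-to-point channels. A computationally unbounded adversary sees all states and messages and orders all deliveries. It may corrupt an agent at any time, up to $f$ agents in total, and it controls that agent from then on. It cannot predict a coin that has not been flipped.

An agent is *uncorrupted* until it is corrupted, and *trustworthy* if it is never corrupted. Messages between trustworthy agents are eventually delivered. Throughout, $1\le f<n/3$ and
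$$\epsilon=1-3f/n\ge 1/n .$$

**Definition 1.** A protocol solves *Byzantine agreement* if all trustworthy agents decide with probability one, they never decide differently, and they decide $x$ whenever they all have input $x$.

**Definition 2.** The *latency* is the time until all trustworthy agents have decided. The unit of time is the largest delay of a message between trustworthy agents.

All communication uses the following primitive.

**Proposition 1** (Reliable broadcast [4])**.** *For $f<n/3$ there is a deterministic protocol with the following properties for each label $(i,r)$.*

1. *If $i$ is trustworthy, the message it broadcasts under this label is delivered by all trustworthy agents within $O(1)$ time. No uncorrupted agent delivers a message under this label that $i$ has not already broadcast.*
2. *If an uncorrupted agent delivers a message under this label, then every trustworthy agent delivers that message, and no other, within $O(1)$ time.*

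## III. Weighted Aggregation of Normalized Draws (WAND)

The parameters are
$$\alpha=\frac{\epsilon}{260},\quad m=\Big\lceil\frac{\sqrt n}{\alpha}\Big\rceil^2,\quad \eta=\frac{\alpha}{16n},\quad T=\Big\lceil\frac{2n\log n}{\alpha^2}\Big\rceil,\quad L=n+3 .$$

**Message graph:** The message broadcast under label $(i,r)$ is called a *vertex* of round $r$. Vertex $(i,0)$ contains $x_i$. Agent $i$ broadcasts $(i,r)$ as soon as it has accepted $n-f$ vertices of round $r-1$, including its own. The new vertex names exactly $n-f$ of them, including its own, as *parents*. It also contains a fresh coin in $\{-1,1\}$ if Step 3 below requires one.

A vertex *sees* itself and all its ancestors. An agent *accepts* a delivered vertex once it has accepted the parents and checked the format, including whether a coin should be present. From now on, "vertex" means one accepted by some uncorrupted agent. By Proposition 1, there is at most one per label.

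Vertices have *states* $(z,\Theta)$, where $z\in[-L,L]$ and $\Theta$ is a symmetric $n\times n$ matrix. States are never transmitted. They are deterministic functions of what a vertex sees, so every agent computes the same state for it. A corrupted agent can therefore only choose its input, parents and coin values, or fall silent.

Iteration $t$ ends in round $R_t$, where $R_0=m+1$ and $R_t=R_{t-1}+5m+1$. Within iteration $t$, let $r_j=R_{t-1}+4j-3$.

> **Algorithm 1: WAND, for agent $i$**
>
> 1. **Initialize.** The state in round 1 is $(L\operatorname{sgn}(\text{sum of the parents' inputs}),\,0)$. In rounds $2,\dots,R_0$, the state is the average of the parents' states.
>
> For $t=1,2,\dots$:
>
> 2. **Check.** Let $(z,\Theta)$ be the state of $(i,R_{t-1})$. If $|z|\ge L-1$ and $i$ is undecided, decide $\operatorname{sgn}(z)$. If $t\equiv1\pmod T$, replace $\Theta$ by $0$.
> 3. **Draw.** For $j=1,\dots,m$, vertex $(i,r_j)$ contains a coin exactly when (a) each of its parents sees all earlier coins of $i$ in this iteration, and (b) those coins have a sum of magnitude less than $\sqrt m$.
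> 4. **Update.** The *update vertex* $(i,r_{m+1})$ has state $\big(L\operatorname{sgn}(z+s),\ \Theta+\eta\Gamma_\alpha\big)$, where $s$ and $\Gamma_\alpha$ are defined in (3) and (5).
> 5. **Average.** In the next $m$ rounds, the state is the average of the parents' states.

Agents keep running after they decide. They can halt by the usual rule [4]: announce the decision, adopt and announce a value after $f+1$ matching announcements, and stop after $2f+1$.

**Temporal aggregation and normalization:** Suppose an update vertex sees $k_i$ coins of agent $i$ from the current iteration, with sum $X_i$. Its *data* are
$$y_i=\frac{X_i}{\sqrt m},\qquad \nu_i=\frac12\Big(y_i^2+\frac{k_i}{m}\Big).\tag{1}$$
Rule (b) enforces $|y_i|\le1$ for every agent, corrupted or not. The number $\nu_i\in[0,1]$ measures how active agent $i$ was. For fair coins, $y_i^2$ and $\nu_i$ have the same expectation.

**Spatial aggregation:** Beliefs lie in the compact convex set
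$$\mathcal U=\{U:\ U\succeq pp^\top,\ \operatorname{tr}U=n-f\},\qquad p_i:=U_{ii}.$$
These constraints force $p_i\in[0,1]$. The set contains $gg^\top$ for the indicator $g$ of any $n-f$ agents. One may read $U_{ij}$ as the belief that both $i$ and $j$ are trustworthy. Define
$$F(\Theta)=\max_{\rho\in\mathcal U/(n-f)}\ \big\{\langle\Theta,\rho\rangle-\operatorname{tr}(\rho\log\rho)\big\}.\tag{2}$$
Let $\rho(\Theta)$ be the maximizer. With $U=(n-f)\rho(\Theta)$, the weights and the aggregate are
$$w_i=\sqrt{(2p_i-1-\epsilon/2)_+},\qquad s=\sum_i w_iy_i .\tag{3}$$

**Learning from a failure:** Define
$$V_{ij}=\frac{w_iw_j}{U_{ij}},\qquad Q_{ij}=\frac{w_iw_j}{2p_ip_j-U_{ij}}.\tag{4}$$
Here and below, a fraction with a zero weight in its numerator is zero. Let $D=\operatorname{diag}(y)$ and $N=DQD$, and let $\beta$ be $z/\sqrt n$ clipped to $[-1,1]$. For $a\in[0,1]$, define
$$\Gamma_a=(1-\beta^2)\big(DVD-\operatorname{diag}(V_{ii}\nu_i)\big)+2\beta\sqrt n\,\operatorname{diag}\Big(\frac{w_iy_i}{p_i}\Big)-aN .\tag{5}$$
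For fair coins $\Gamma_0$ has mean zero, so the true set of trustworthy agents scores about zero. In contrast, $V$ is chosen so that the score of the current belief depends on the coins only through $s$ and $\nu$:
$$\langle\Gamma_0,U\rangle=(1-\beta^2)\Big(s^2-\sum_iw_i^2\nu_i\Big)+2\beta\sqrt n\,s .\tag{6}$$
If the adversary keeps $z+s$ near zero, this score is strongly negative, no matter which agents did the cancelling.

## IV. Convergence Properties of WAND

The first lemma limits what the scheduler can do.

**Lemma 1.** *The following hold in every execution.*

1. *All trustworthy agents complete round $r$ by time $O(r)$.*
2. *In any norm, each averaging round at least halves the largest distance between states.*
3. *Every update vertex sees all coins of each agent in its iteration, except possibly the last.*
4. *The data of every update vertex satisfy $\sum_iw_i^2\nu_i\ge\frac12\big(\sum_iw_i^2-f\big)$ for all $w\in[0,1]^n$.*

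The second lemma shows that dividing by $U_{ij}$ in (4) is harmless.

**Lemma 2.** *Let $U\in\mathcal U$, $y\in[-1,1]^n$, $\nu\in[0,1]^n$, and $a\in[0,1]$. Then:*

1. *Identity (6) holds, and $\sum_iw_i^2\ge f+\epsilon n/2$.*
2. *If $w_iw_j>0$, both denominators in (4) are at least $\epsilon/8$. Moreover, $-Q\preceq V\preceq Q$ and $Q_{ii}\le2$.*
3. *$\|\Gamma_a\|\le7n$ and $\Gamma_a^2\preceq16nN+18nI$.*

We can now state the main result.

**Theorem 1.** *For every $1\le f<n/3$, WAND solves Byzantine agreement with expected latency*
$$O\big(n^2\log n/\epsilon^4\big).$$
*For every integer $k\ge1$, the latency is $O(kn^2\log n/\epsilon^4)$ with probability at least $1-n^{-k}$.*

*Proof outline:* Call an iteration *failed* if two of its update vertices compute different signs. An iteration that does not fail makes everyone decide. In a failed iteration $z+s$ is nearly zero, so (6) lowers $F$ by order $\eta\epsilon$. On the other hand, $F$ is at least the cumulative score of the trustworthy agents, and matrix concentration shows that this score falls much more slowly. Since $F(0)\le\log n$, it is unlikely that $T$ consecutive iterations fail. Each iteration has $5m+1$ rounds. $\square$

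The complete proof is in Appendix A.

**Remark 1.** Local computation is polynomial in $n$ per round. Problem (2) maximizes a strongly concave function over a semidefinite set, so the ellipsoid method solves it to inverse-polynomial accuracy. All agents use the same deterministic routine and keep $w\in[0,1]^n$. The rounding error is absorbed by the term $E_t$ in (8) below.

## V. Lower Bound for the Weighted Coin Game

The following game abstracts the coin used in [5]–[7] and in WAND.

**Definition 3.** In each iteration a referee, who knows the past, picks a length $m\ge1$ and weights $w\in[0,\infty)^n$. The adversary names $f$ *delayed* agents, and each of them flips one *pending* coin $c_i$. The other agents flip up to $m$ coins each, and the referee may stop any of them early. Let $S$ be the weighted sum of these latter coins.

The referee *wins* if $S+\sum_{i\in I}w_ic_i$ has the same nonzero sign for every set $I$ of delayed agents. The *cost* is the sum of the lengths used. Over the whole game, the adversary may adaptively corrupt $f$ agents and choose their coins.

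**Theorem 2.** *Let $n\ge32$ and $n/4\le f<n/3$. For every deterministic referee there is an adversary against which, with probability at least $3/4$, the referee does not win within cost $10^{-9}n^2$. Conversely, some referee wins at expected cost $O(n^2\log n/\epsilon^4)$ against every adversary.*

The proof is in Appendix D. Improving the exponent $2$ therefore requires more than a better choice of weights or window lengths.

## VI. Special Cases

### A. Optimal Resilience

If $n=3f+1$, then $\epsilon=1/n$ and Theorem 1 gives expected latency $O(n^6\log n)$. No change to the protocol is needed.

### B. Few Faults

If $n\ge4f$, let the first $4f$ agents run WAND among themselves, with $\epsilon=1/4$. Every other agent decides after $f+1$ matching announcements from them. The expected latency is $O(f^2\log(2f))$.

## VII. Conclusions and Future Work

We showed that asynchronous Byzantine agreement against a full-information adaptive adversary takes $O(n^2\log n)$ expected time for every constant fraction of faults below $1/3$. Normalized reports make each failure of the coin a bounded step of a learning process, and only $O(n\log n)$ such steps are likely. Two questions remain. The first is whether the bound of Theorem 2 extends to arbitrary protocols. The second is whether the factor $\epsilon^{-4}$ can be removed.

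## Appendix

### A. Proof of Theorem 1

We use three standard facts [19], [20]. Let $A,B$ be symmetric, let $\rho,\rho'$ be positive semidefinite with trace one, and let $\mathsf D(\rho'\|\rho)=\operatorname{tr}\rho'(\log\rho'-\log\rho)$.

- Golden–Thompson: $\operatorname{tr}e^{A+B}\le\operatorname{tr}(e^Ae^B)$.
- Gibbs: $\langle A,\rho'\rangle-\operatorname{tr}(\rho'\log\rho')\le\log\operatorname{tr}e^A$.
- Pinsker: $\mathsf D(\rho'\|\rho)\ge\frac12\|\rho'-\rho\|_{\rm tr}^2$.

We also use $e^B\preceq I+B+B^2$ for $\|B\|\le1$.

**Lemma 3.** *The function $F$ is convex and 1-Lipschitz in operator norm. Moreover,*
$$F(\Theta+B)\le F(\Theta)+\log\langle\rho(\Theta),e^B\rangle,\qquad \|\rho(\Theta)-\rho(\Theta')\|_{\rm tr}\le\|\Theta-\Theta'\|.$$

*Proof.* The first two properties are immediate from (2). With $\bar p=1-f/n$, the set $\mathcal U$ contains the positive definite matrix $\bar p^2\mathbf 1\mathbf 1^\top+\bar p(1-\bar p)I$. Entropy has infinite slope at singular matrices, so $\rho=\rho(\Theta)$ is positive definite. First-order optimality gives, for every feasible $\rho'$,
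$$\langle\Theta,\rho'\rangle-\operatorname{tr}(\rho'\log\rho')\le F(\Theta)-\mathsf D(\rho'\|\rho).\tag{7}$$
Add $\langle B,\rho'\rangle$ to both sides, then apply Gibbs with $A=B+\log\rho$ and Golden–Thompson. This gives the first inequality.

For the second, take $\rho'=\rho(\Theta')$ and add (7) to its version with $\Theta$ and $\Theta'$ exchanged. Pinsker then gives $\|\rho-\rho'\|_{\rm tr}^2\le\langle\Theta-\Theta',\rho-\rho'\rangle$, and the claim follows. $\square$

**Step 1: Agreement and validity.** By Lemma 1(2), the values of $z$ in round $R_t$ differ by at most $2L2^{-m}\le1$. Take the first $t$ for which one of them has magnitude at least $L-1$, and suppose it is positive. Then all of them are at least $L-2>n\ge|s|$. Hence all later states have $z=L$, and every trustworthy agent decides $1$ by round $R_{t+1}$. The negative case is symmetric.

Suppose all trustworthy inputs equal $x$. Every vertex of round 1 has at least $n-2f>f$ trustworthy parents, so its state has $z=xL$. The decision is then $x$.

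If iteration $t$ does not fail, all states of round $R_t$ have the same $z\in\{-L,L\}$, so everyone decides. A *phase* is a block of $T$ iterations that starts with a reset of $\Theta$. We show that, conditionally on the past, all iterations of a phase fail with probability at most $1/n$. A phase has $T(5m+1)=O(n^2\log n/\epsilon^4)$ rounds, so Lemma 1(1) then gives the theorem.

**Step 2: Reference states.** Number the iterations of the phase $1,\dots,T$. Let $\tau_t$ be the first time at which an uncorrupted agent accepts a vertex of round $R_t$. Let $(z_t,\Theta_t)$ be the state of that vertex, with $\Theta_0=0$ because of the reset. This state is determined at time $\tau_t$. Uncorrupted agents flip coins of iteration $t$ only after $\tau_{t-1}$.

For an update vertex $u$ of iteration $t$, let $s^u$ and $\Gamma_a^u$ be computed from the data of $u$ and the *reference* state $(z_{t-1},\Theta_{t-1})$. The vertex actually uses its author's state, and we now bound the difference.

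Since $n\ge4$ and $\epsilon\ge1/n$, we have $T\le n^{14}$ and $\eta\alpha\ge n^{-14}$. Lemma 2(3) gives $\|\Theta\|\le7n\eta T\le T$ for all states. So the author's state is within $\delta=2^{-m}n^{15}$ of the reference state, and by Lemma 3 the entries of $U$ differ by at most $n\delta$.

By Lemma 2(2), formulas (4) and (5) are unchanged if each denominator is replaced by its maximum with $\epsilon/8$. The only non-Lipschitz operation is the square root in (3). Hence the actual $z+s$ and $\Gamma_\alpha$ differ from $z_{t-1}+s^u$ and $\Gamma^u_\alpha$ by at most $n^{10}\sqrt\delta$. This is at most $n^{-20}$, because $m\ge260^2n$.

Averaging forms convex combinations. So there are convex weights $\lambda_u$ with
$$\Theta_t=\Theta_{t-1}+\eta\sum_u\lambda_u\Gamma^u_\alpha+E_t,\qquad\|E_t\|\le\eta\alpha.\tag{8}$$

**Step 3: A failed iteration lowers $F$.** Suppose iteration $t$ fails. Write $z=z_{t-1}$, $\rho=\rho(\Theta_{t-1})$ and $U=(n-f)\rho$. By Lemma 1(3), any two values $s^u$ differ by at most $n/\sqrt m\le\alpha\sqrt n$. Two update vertices computed opposite signs, so
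$$|z+s^u|\le2\alpha\sqrt n\quad\text{for every }u.$$
Fix $u$ and write $s=s^u$. Lemmas 1(4) and 2(1) give $A:=\sum_iw_i^2\nu_i\ge\epsilon n/4$.

If $|z|\le\sqrt n$, then $\beta\sqrt n=z$, and (6) gives
$$\langle\Gamma^u_0,U\rangle\le(s+z)^2-\beta^2n-(1-\beta^2)A\le4\alpha^2n-\frac{\epsilon n}4\le-\frac{\epsilon n}5 .$$
If $|z|>\sqrt n$, then $\beta=\operatorname{sgn}(z)$, and (6) gives
$$\langle\Gamma^u_0,U\rangle=2\sqrt n\,\big(\beta(s+z)-|z|\big)\le-n.$$
In both cases $\langle\Gamma_0^u,\rho\rangle\le-\epsilon/5=-52\alpha$.

By Lemma 2(3) and $16n\eta=\alpha$,
$$e^{\eta\Gamma^u_\alpha}\preceq I+\eta(\Gamma^u_0-\alpha N)+\eta^2(16nN+18nI)=I+\eta\Gamma_0^u+\tfrac98\eta\alpha I .$$
Lemma 3 now yields $F(\Theta_{t-1}+\eta\Gamma_\alpha^u)\le F(\Theta_{t-1})-50\eta\alpha$. By (8), convexity, and the Lipschitz property, $F(\Theta_t)\le F(\Theta_{t-1})-49\eta\alpha$. If all $T$ iterations fail, then
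$$F(\Theta_T)\le\log n-49\eta\alpha T.\tag{9}$$

**Step 4: Concentration of the fair coins.** For every agent $i$, consider the coins of iteration $t$ that it flips before $\tau_t$ while uncorrupted. Let $\tilde X_i$ be their sum and $\tilde k_i$ their number, and define $\tilde y,\tilde\nu$ by (1). Let $\tilde\Gamma_t$ be the matrix $\Gamma_{3\alpha}$ built from $(\tilde y,\tilde\nu)$ and the reference state $(z_{t-1},\Theta_{t-1})$. It is determined at time $\tau_t$.

Order these flips in time. There are at most $nm$ of them, and each is fair given the past. Hence $\tilde X_i$, $\tilde X_i^2-\tilde k_i$, and $\tilde X_i\tilde X_j$ for $i\ne j$ are bounded martingales along the flips. Write $\mathbb E'$ for expectation given the history at $\tau_{t-1}$. Optional stopping gives
$$\mathbb E'\tilde y_i=0,\qquad\mathbb E'\tilde y_i\tilde y_j=0\ \ (i\ne j),\qquad\mathbb E'\tilde y_i^2=\mathbb E'\tilde\nu_i\le1 .$$
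So for these data $\mathbb E'\Gamma_0=0$ and $\mathbb E'N\preceq2I$. By Lemma 2(3),
$$\mathbb E'e^{-\eta\tilde\Gamma_t}\preceq(1+6\eta\alpha+50n\eta^2)I\preceq(1+10\eta\alpha)I .$$
Applying Golden–Thompson once per iteration gives $\mathbb E\operatorname{tr}\exp(-\eta\sum_t\tilde\Gamma_t)\le ne^{10\eta\alpha T}$. By Markov's inequality, with probability at least $1-1/n$,
$$\eta\sum_{t=1}^T\tilde\Gamma_t\succeq-(2\log n+10\eta\alpha T)I.\tag{10}$$
This is a matrix inequality, so it may be tested on a set of agents that is known only at the end of the execution.

**Step 5: The trustworthy agents keep $F$ large.** Let $g$ be the indicator of any $n-f$ trustworthy agents. Fix an iteration $t$ and an update vertex $u$ with data $(y,\nu)$.

The vertex accepted at $\tau_t$ sees some update vertex of iteration $t$. By Lemma 1(3), each trustworthy agent has therefore flipped all its coins of the iteration before $\tau_t$, except possibly the last. The same lemma applies to $u$. Thus on the support of $g$,
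$$|y_i-\tilde y_i|\le1/\sqrt m,\qquad|\nu_i-\tilde\nu_i|\le2/\sqrt m .$$
Put $\xi_i=g_iy_i$, $\tilde\xi_i=g_i\tilde y_i$ and $e=\xi-\tilde\xi$, and write $\|v\|_Q^2=v^\top Qv$. Since $|Q_{ij}|\le2$, we have $\|e\|_Q^2\le2n^2/m\le2\alpha^2n$. Since $-Q\preceq V\preceq Q$,
$$|\xi^\top V\xi-\tilde\xi^\top V\tilde\xi|\le2\|\tilde\xi\|_Q\|e\|_Q+\|e\|_Q^2\le\alpha\|\tilde\xi\|_Q^2+(1+1/\alpha)\|e\|_Q^2 .$$
Also $\alpha\|\xi\|_Q^2\le2\alpha\|\tilde\xi\|_Q^2+2\alpha\|e\|_Q^2$.

Because $p_i^2\ge2p_i-1$, we have $w_i\le p_i$ and $V_{ii}\le1$. So each of the two diagonal terms in (5) changes the quadratic form at $g$ by at most $2\alpha n$. Altogether,
$$g^\top\Gamma^u_\alpha g\ge g^\top\tilde\Gamma_tg-(1+1/\alpha+2\alpha)\,2\alpha^2n-4\alpha n\ge g^\top\tilde\Gamma_tg-8\alpha n .$$
The matrix $gg^\top/(n-f)$ is feasible in (2), and $8\alpha n/(n-f)\le12\alpha$. On the event (10), equation (8) therefore gives
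$$F(\Theta_T)\ge\frac{g^\top\Theta_Tg}{n-f}\ge-2\log n-(10+12+1)\eta\alpha T.\tag{11}$$

Inequalities (9) and (11) together imply $26\eta\alpha T\le3\log n$. This is false, because $\eta\alpha T\ge(\log n)/8$. So on the event (10), some iteration of the phase does not fail. $\square$

### B. Proof of Lemma 1

1) Suppose all trustworthy agents have accepted all trustworthy vertices of round $r$. Then each has broadcast its vertex of round $r+1$ and has delivered all ancestors of that vertex. By Proposition 1, all trustworthy agents accept it within $O(1)$ further time. The claim follows by induction.

2) Two parent sets in the same round have size $n-f$, and each contains at most $f$ vertices outside the other. The two averages therefore differ by at most $f/(n-f)<1/2$ times the previous diameter.

3) Let the last coin of agent $i$ lie in round $r_j$. By rule (a), all $n-f$ parents of that vertex see the earlier coins of $i$. An update vertex has an ancestor in round $r_j$. That ancestor shares a parent with $(i,r_j)$, because $2(n-f)>n$.

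4) Fix $j$ and write $r=r_j$. Round $r+2$ has at least $n-f$ vertices, each with $n-f$ parents. So some vertex $v$ of round $r+1$ has at least $(n-f)^2/n>f$ children. Every vertex of round $r+3$ omits only $f$ authors, so one of these children is among its parents. Let $\mathcal C_j$ be the $n-f$ authors of the parents of $v$. For $i\in\mathcal C_j$, every vertex of round $r_j+3$ or later sees $(i,r_j)$.

Fix an agent $i$ and let $j_1<\dots<j_\ell$ be the indices with $i\in\mathcal C_j$. Suppose $\ell\ge1$. Every update vertex sees all vertices of $i$ up to round $r_{j_\ell}$. Rule (a) holds for $i$ at the $\ell$ distinct indices $1,j_1+1,\dots,j_{\ell-1}+1$, all of which are at most $j_\ell$.

If rule (b) also holds at all of them, then $k_i\ge\ell$. Otherwise the sum of the coins of $i$ has reached $\pm\sqrt m$ and never changes again, so $y_i^2=1$. In both cases $\nu_i\ge\ell/(2m)$, which also holds for $\ell=0$. Hence
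$$\sum_iw_i^2\nu_i\ge\frac1{2m}\sum_{j=1}^m\sum_{i\in\mathcal C_j}w_i^2\ge\frac12\Big(\sum_iw_i^2-f\Big).\qquad\square$$

### C. Proof of Lemma 2

We prove part 2 first. Restrict attention to agents with $w_i>0$, for which $p_i>1/2$. Since $U-pp^\top\succeq0$, there are vectors $b_i$ with
$$U_{ij}=p_ip_j(1+\langle b_i,b_j\rangle),\qquad 1-\|b_i\|^2=\frac{2p_i-1}{p_i}\ge\frac\epsilon2 .$$
The denominators in (4) equal $p_ip_j(1\pm\langle b_i,b_j\rangle)$, which is at least $\epsilon/8$. For $k\ge0$, define
$$P^{(k)}_{ij}=\frac{w_iw_j}{p_ip_j}\langle b_i,b_j\rangle^k .$$
Each $P^{(k)}$ is a Gram matrix, of the vectors $(w_i/p_i)b_i^{\otimes k}$. Geometric series give $V=\sum_k(-1)^kP^{(k)}$ and $Q=\sum_kP^{(k)}$. Hence $-Q\preceq V\preceq Q$. Finally, $Q_{ii}=w_i^2/(p_i(2p_i-1))\le2$.

For part 1, identity (6) follows from $V_{ij}U_{ij}=w_iw_j$ and $U_{ii}=p_i$. Also,
$$\sum_iw_i^2\ge2(n-f)-n-\epsilon n/2=f+\epsilon n/2 .$$

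For part 3, write $\Gamma_a=H+J$ with $H=(1-\beta^2)DVD-aN$ and $J$ diagonal. Since $w_i\le p_i$, we have $\|J\|\le1+2\sqrt n\le3\sqrt n$. By part 2, $-2N\preceq H\preceq2N$ and $\|N\|\le\operatorname{tr}N\le2n$.

Thus $H=2N^{1/2}KN^{1/2}$ for a symmetric $K$ with $\|K\|\le1$. This gives $\|H\|\le4n$ and $H^2\preceq4\|N\|N\preceq8nN$. The claims follow from $\|\Gamma_a\|\le\|H\|+\|J\|$ and $\Gamma_a^2\preceq2H^2+2J^2$. $\square$

### D. Proof of Theorem 2

**Step 1: Fair coins often stall the referee.** The adversary delays the $f$ agents of largest weight. Let $\omega$ be the smallest of their weights. If $\omega=0$, then $S=0$ and the referee does not win. Otherwise put $R=f\omega/4$.

Let $\mathcal E$ be the event that at least $f/4$ pending coins have each sign and that $|S|<R$. On $\mathcal E$ the referee does not win, because including all positive or all negative pending coins produces both signs.

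With fair coins, Chebyshev's inequality gives the first condition probability at least $1-4/f\ge e^{-8/f}$, since $f\ge8$. For the second, let $h(x)=\cos(\pi x/2R)$ for $|x|<R$ and $h(x)=0$ otherwise. For $0\le w\le\omega$,
$$\tfrac12\big(h(x+w)+h(x-w)\big)\ge h(x)\cos(2\pi/f)\ge h(x)e^{-4\pi^2/f^2}.$$
The sum $S$ has at most $nm$ terms, each of weight at most $\omega$. So, given the pending coins, $\mathbb P(|S|<R)\ge\mathbb Eh(S)\ge e^{-4\pi^2nm/f^2}$. Since $f\ge n/4$, we obtain $\mathbb P(\mathcal E)\ge e^{-700m/n}$.

**Step 2: A target law.** Let $c=10^{-9}$. Let $\mathbb Q$ be the law of the coins in which each iteration is conditioned on $\mathcal E$, for as long as the total cost stays within $cn^2$. Iterations with $\omega=0$ need no conditioning. Under $\mathbb Q$ the referee does not win within that cost.

By Step 1, the relative entropy of $\mathbb Q$ with respect to fair coins is at most $700cn$. For each coin, let $\mu$ be its mean under $\mathbb Q$ given the earlier coins. The chain rule and Pinsker's inequality give
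$$\mathbb E_{\mathbb Q}\sum_{\text{coins}}\mu^2\le1400cn .\tag{12}$$

**Step 3: Producing $\mathbb Q$ with few corruptions.** Let $\theta=1/32$. The adversary first corrupts a random set $\mathcal S$ that contains each agent independently with probability $\theta$. Let $q_i$ be the conditional probability that $i\notin\mathcal S$, given the coins so far.

Before a flip of agent $i$, the adversary *marks* $i$ if $|\mu|>\theta/2$ or $|q_i-(1-\theta)|>\theta/2$. Coins are then produced as follows.

- A marked agent is corrupted and stays marked. Its coins are drawn with mean $\mu$.
- An unmarked agent in $\mathcal S$ draws its coin with mean $\mu/(1-q_i)$. This is possible because $|\mu|\le\theta/2\le1-q_i$.
- Every other agent flips fairly.

Marking depends only on the coins so far. By induction, the events $i\in\mathcal S$ remain independent given the coins, and each coin has conditional mean $\mu$. So the coins have law $\mathbb Q$.

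When an unmarked agent $i$ flips $\sigma\in\{-1,1\}$, Bayes' rule replaces $q_i$ by $q_i/(1+\mu\sigma)$. No other flip changes $q_i$. Hence $q_i$ is a martingale started at $1-\theta$, whose increments have conditional variance at most $2\mu^2$. By Kolmogorov's maximal inequality and Markov's inequality,
$$\mathbb P(i\text{ is marked})\le\frac{8+4}{\theta^2}\ \mathbb E_{\mathbb Q}\sum_{\text{coins of }i}\mu^2 .$$
By (12), the expected number of corruptions is at most
$$\theta n+12\cdot1400\,cn/\theta^2\le n/16\le f/4.$$
The adversary gives up if it would need more than $f$ corruptions. This happens with probability at most $1/4$, which proves the lower bound.

**Step 4: The upper bound.** The referee uses the length $m$, stopping rule (b), weights (3), update (5) and resets of WAND, with $z=0$. It computes the data from the coins that are not pending. Parts 3 and 4 of Lemma 1 then hold directly, and an iteration that the referee does not win has $|s|\le n/\sqrt m$. Steps 3–5 of Appendix A apply with $E_t=0$. Each phase costs $Tm$ and is won with probability at least $1-1/n$. $\square$
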